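# Mating infinitely renormalizable quadratic polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Quadratic Mating Conjecture for pairs of parameters on the boundary of the Mandelbrot set that have locally connected Julia sets and infinitely many primitive renormalizations. No bound on the combinatorics is required. In particular, any two primitive Feigenbaum polynomials from non-conjugate limbs are conformally mateable.

## 1. Introduction

### 1.1. Historical background

In the early 1980s Douady and Hubbard noticed that many quadratic rational maps can be assembled from two polynomials, by gluing their filled Julia sets along opposite external angles [Do]. Such a *mating* cannot exist if the two parameters lie in complex conjugate limbs of the Mandelbrot set $\mathcal M$. Rees, Tan and Shishikura proved that there is no other obstruction for postcritically finite polynomials [R, T, S]. Milnor's Quadratic Mating Conjecture [M] predicts the same beyond this class.

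Haïssinsky and Tan extended the result to geometrically finite polynomials [HT], and Yampolsky and Zakeri mated Siegel polynomials of bounded type [YZ]. Matings with the basilica $z^2-1$ were constructed by Aspenberg and Yampolsky [AY] and by Dudko [Du]. These results use either finite critical orbits or Fatou components of the rational map.

Neither is available when both polynomials are infinitely renormalizable: the critical points are recurrent, and the Julia set of the mating is the whole sphere. We know of no earlier mateability theorem for such pairs. The closest results concern primitive tuning of polynomials, due to Shen and Wang [SW], and compactness of Sierpiński hyperbolic components, due to Dudko and Luo [DLu].

### 1.2. The main theorem and its consequences

Write $f_c(z)=z^2+c$. A renormalization is *primitive* if its little Julia sets are pairwise disjoint. Conformal mateability is defined in §2.2.

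**Theorem A.** *Let $c_1,c_2\in\partial\mathcal M$ lie in non-conjugate limbs. Suppose that each $f_{c_j}$ has a locally connected Julia set and infinitely many primitive renormalizations. Then $f_{c_1}$ and $f_{c_2}$ are conformally mateable.*

Local connectivity is needed to define the mating. The condition $c_j\in\partial\mathcal M$ is automatic if hyperbolicity is dense.

An infinitely renormalizable polynomial is called *Feigenbaum* if the ratios of its consecutive renormalization periods are bounded. Its Julia set is then locally connected, and the little copies of $\mathcal M$ containing it shrink to a point. This is due to Kahn [K] in the primitive case and to Dudko and Lyubich [DL] in general. So both side conditions hold:

**Theorem B.** *Any two Feigenbaum polynomials from non-conjugate limbs, each with infinitely many primitive renormalizations, are conformally mateable. In particular, such a polynomial can be mated with itself unless it lies in the $1/2$-limb.*

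The same applies to the unbounded combinatorics treated in [KL2]. Our proof uses only finitely many renormalization levels, which gives a stronger statement. Recall that a *dendrite* is a locally connected continuum containing no Jordan curve.

**Theorem C.** *Let $c_1,c_2$ lie in non-conjugate limbs and have infinitely many primitive renormalizations each. There are little copies $\mathcal M_j\ni c_j$ such that $f_{c_1'}$ and $f_{c_2'}$ are conformally mateable whenever $c_j'\in\partial\mathcal M_j$ and both filled Julia sets are dendrites.*

**Remark 1.1.** We do not treat polynomials all of whose renormalizations are satellite, such as the period-doubling Feigenbaum polynomial. Nor do we address uniqueness of the mating.

### 1.3. Plan of the proof

We approximate both polynomials by superattracting ones. Fix a deep primitive level, and let $\Sigma$ be the complement of the two cycles of little Julia sets in the approximating mating $R$. The main task is to prevent $\Sigma$ from degenerating.

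Following Kahn [K], we describe degeneration by wide rectangles joining little Julia sets. In §3 we bound the quasiconformal distortion of $\Sigma$ linearly by their total width. As a result, only finitely many homotopy classes of rectangles matter.

Under $R^k$, a curve crossing a wide rectangle becomes a path through at least $\ell$ rectangles. If $R^k$ has degree $d$ on the little Julia set where the curve starts, then the rectangle carries at most a fraction $d/\ell$ of the total width (§5). This estimate rests on the fact that wide families cannot cross, which also underlies the Quasi-Additivity Law of Kahn and Lyubich [KL1].

The degree $d$ doubles only once per period, and in §4 we show that at a deep primitive level $\ell$ grows faster. So $\Sigma$ cannot degenerate. In §6 we pass to the limit and identify it with the mating.

## 2. Matings, tunings, and holes

### 2.1. Outline

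A *center* is a quadratic polynomial with a periodic critical point. It is *primitive* if its bounded Fatou components have pairwise disjoint closures. By a *pair of centers* $(P_1,P_2)$ we always mean two centers of periods $p_1,p_2\ge2$ from non-conjugate limbs.

After recalling matings and tunings, we show that deep primitive levels do not touch each other in the mating. We then introduce

- the model map $R_\circ$ and its tunings $R$;
- the holes $K_U$ of $R$, indexed by the Fatou components $U$ of $R_\circ$;
- the complements $\Sigma_\circ$, $\Sigma$ of the periodic holes, and their preimages $\Sigma_\circ^k$, $\Sigma^k$.

### 2.2. Matings

If $J(f)$ is connected and locally connected, let $\gamma_f:\mathbb R/\mathbb Z\to J(f)$ be its Carathéodory loop. *Ray equivalence* on $K(f_1)\sqcup K(f_2)$ is generated by $\gamma_{f_1}(t)\sim\gamma_{f_2}(-t)$.

A *conformal mating* of $f_1$ and $f_2$ is a quadratic rational map $R$ with continuous maps $\varphi_j:K(f_j)\to\widehat{\mathbb C}$, conformal in the interiors, such that

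- $\varphi_j\circ f_j=R\circ\varphi_j$;
- the images of $\varphi_1$ and $\varphi_2$ cover the sphere;
- two points have the same image if and only if they are ray equivalent.

Gluing the two dynamical planes along their circles at infinity gives a sphere with a double branched covering, the *formal mating*. The maps $\varphi_j$ extend to a map $\Phi$ of this sphere that is constant on closed external rays. Its fibers are connected, so $\Phi$ is a uniform limit of homeomorphisms [Y].

**Theorem 2.1** ([R, T, S]). *Postcritically finite quadratic polynomials from non-conjugate limbs are conformally mateable.*

The mating of a pair of centers is hyperbolic. By Pilgrim's theorem [P], a postcritically finite quadratic rational map that is not conjugate to a polynomial has only Jordan Fatou components. Hence $\varphi_j$ is injective on each closed Fatou component, and we use the same letter for the component and its image.

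### 2.3. Tuning

Let $P$ be a center of period at least $2$. Each bounded Fatou component $U$ is mapped univalently onto the critical one by some iterate. This defines internal angles on $\partial U$.

Let $f=P*g$ be the tuning of $P$ by $g$, and assume that $J(f)$ and $J(g)$ are locally connected. Two points of the same $\partial U$ form a *leaf* if $\gamma_g$ takes equal values at their angles. We use the standard description of tuning [DH, H]:

- There is a continuous surjection $\pi_f:J(P)\to J(f)$ with $\gamma_f=\pi_f\circ\gamma_P$, and the relation $\pi_f(x)=\pi_f(y)$ is generated by leaves.
- The set $\pi_f(\partial U)$ bounds a little filled Julia set $K_U\cong K(g)$, and $\pi_f|\partial U$ corresponds to $\gamma_g$.

Consequently, if $f_j=P_j*g_j$, then

$$\text{ray equivalence for }(f_1,f_2)\text{ is generated by that for }(P_1,P_2)\text{ and by leaves.}\tag{2.1}$$

### 2.4. Separated pairs

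**Lemma 2.2.** *Let $G$ be a hyperbolic rational map and let $Z\subset J(G)$ be compact. If $G$ maps $Z$ injectively into itself, then $Z$ is finite.*

*Proof.* Use an expanding metric. By injectivity and compactness, there are $\varepsilon>0$ and $\lambda<1$ such that $d(x,y)\le\lambda\, d(Gx,Gy)$ whenever $x,y\in Z$ and $d(Gx,Gy)\le\varepsilon$. Cover $Z$ by $N$ sets of diameter at most $\varepsilon$. Their $n$th preimages in $Z$ have diameter at most $\lambda^n\varepsilon$, so $|Z|\le N$. ∎

**Lemma 2.3.** *In the mating $R_\circ$ of a pair of centers, two distinct periodic Fatou components have finitely many common boundary points.*

*Proof.* Let $Z=\partial U\cap\partial U'$, and let $G$ be the first iterate fixing both $U$ and $U'$. The map $R_\circ$ is injective on the closure of each non-critical component. So Lemma 2.2 applies unless the orbit of the pair $\{U,U'\}$ contains the pair of critical components. Since $R_\circ$ is finite-to-one, it remains to treat the case where $U$ and $U'$ contain the two critical values.

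Suppose $Gx=Gx'$ for distinct $x,x'\in Z$. Since $G$ restricts to coverings of the Jordan curves $\partial U$ and $\partial U'$, its local inverse branches at points of $Z$ map $Z$ into $Z$. These branches are contractions. Closing up an almost recurrent segment of an orbit, and pulling back the resulting periodic point, shows that eventually periodic points are dense in $Z$. Take one near $Gx$. It has preimages in $Z$ near $x$ and near $x'$, and one of them, say $z$, is strictly preperiodic.

Let $t_1,t_2$ be the internal angles of $z$ in the two components. Let $g_j$ be the Misiurewicz polynomial whose critical value is $\gamma_{g_j}(t_j)$. By (2.1), the critical values of $P_1*g_1$ and $P_2*g_2$ are joined in the formal mating by an arc made of rays. The preimage of this arc is a Jordan curve inside a single ray class.

On the other hand, these polynomials are mateable by Theorem 2.1. The complement of a ray class is the $\Phi$-preimage of a punctured sphere, so it is connected. Since ray classes have empty interior, this is a contradiction. Thus $G|Z$ is injective, and $Z$ is finite. ∎

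A pair of centers is *separated* if all Fatou components of its mating have pairwise disjoint closures.

**Proposition 2.4.** *For every pair of centers $(P_1,P_2)$ there is $n$ with the following property. If the centers $P_j'=P_j*Q_j$ are primitive and have periods greater than $n$, then $(P_1',P_2')$ is separated.*

*Proof.* Let $R_\circ$ be the mating of $P_1$ and $P_2$. Let $Z_j\subset J(P_j)$ consist of the boundary points of periodic components that, in the plane of $R_\circ$, also lie on the boundary of another periodic component. By Lemma 2.3 these sets are finite. Two distinct components that touch have distinct images, because they are Jordan domains and $R_\circ$ is locally injective on its Julia set. So $Z_j$ is forward invariant. Put $n=\max|Z_j|$.

Suppose that two Fatou components touch in the mating of $P_1'$ and $P_2'$. Then there are ray equivalent points $a,b$ on the boundaries of the corresponding polynomial components, and $a\ne b$ by primitivity. Say $a\in\partial K_U$ and $b\in\partial K_{U'}$. By (2.1), they are represented by points of $\partial U$ and $\partial U'$ joined in $J(R_\circ)$ by a chain of leaves.

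Since $a\neq b$, either $U\ne U'$ or the chain uses a leaf of another component. In both cases $a$ is represented by a point of $\partial U$ at which $U$ touches another component of $R_\circ$. This point eventually lands in $Z_1\cup Z_2$, so $a$ lands on a cycle of period at most $n$.

But $a$ also lands on the boundary of a periodic Fatou component of $P_1'$ or $P_2'$. By primitivity, all periodic points there have period greater than $n$. ∎

### 2.5. Holes

Fix a separated pair $(P_1,P_2)$, and call its mating $R_\circ$ the *model*. For any two centers $g_1,g_2$, we call the mating $R$ of $P_1*g_1$ and $P_2*g_2$ a *tuning* of the model.

By (2.1), there is a semiconjugacy $\pi:J(R_\circ)\to J(R)$ that identifies only the endpoints of leaves. Hence the little Julia sets $K_U$ embed in the plane of $R$ as pairwise disjoint, full, locally connected continua. We call them *holes*. The holes of the model are its closed Fatou components. Set

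$$\Sigma=\widehat{\mathbb C}\setminus\bigcup_{U\text{ periodic}}K_U,\qquad \Sigma^k=R^{-k}(\Sigma),$$

and define $\Sigma_\circ,\Sigma_\circ^k$ in the same way. The surface $\Sigma^k$ is obtained from $\Sigma$ by removing finitely many non-periodic holes, and $R^k:\Sigma^k\to\Sigma$ is an unbranched covering.

Extend $\pi$ to a monotone map $\overline U\to K_U$ for each periodic $U$, by collapsing convex hulls of leaves. Extend it to the other components by pulling back. The result is a monotone map of the sphere with non-separating fibers. Its restrictions $\Sigma_\circ^k\to\Sigma^k$ are properly homotopic to orientation-preserving homeomorphisms, and they respect both the inclusions and the coverings. This *marking* identifies homotopy classes of paths for all tunings.

## 3. Width and dilatation

Constants in this section depend only on the separated pair, unless a subscript indicates otherwise.

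### 3.1. Wide rectangles

The *width* of a family of curves is the infimal area of a conformal metric in which all its curves have length at least $1$. Width is subadditive. A holomorphic map does not increase it, and a map of degree $d$ divides it by at most $d$.

A proper path in $\Sigma$ is *essential* if it is not properly homotopic into a small neighborhood of a hole. An *arc* is a proper homotopy class of essential paths.

For a periodic hole $K$, let $A_K$ be the corresponding covering annulus of $\Sigma$. Put

$$W_K=1/\operatorname{mod}A_K,\qquad W=\sum_K W_K .$$

The closed geodesic around $K$ cuts off an embedded half of $A_K$, the *collar* of $K$. Distinct collars are disjoint. Gluing $A_K$ to $K$ gives a disk $\widehat K$ with a natural holomorphic map to the sphere. The same objects are defined for $\Sigma^k$, whose total width is $2^kW$.

The thin-thick decomposition ([K, §3], [DL, §3.3]) assigns to at most $3(p_1+p_2)$ arcs $\alpha$ pairwise disjoint embedded rectangles $\Pi_\alpha$. Each has height $1$ and width $X(\alpha)$, and its vertical segments represent $\alpha$. The widths of the rectangles ending at $K$, counted once for each such end, add up to $W_K-O(1)$. In particular,

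$$2\sum_\alpha X(\alpha)=W-O(1).\tag{3.1}$$

Moreover,

$$\text{the essential paths contained in no }\Pi_\alpha\text{ form a family of width }O(1).\tag{3.2}$$

To see this, lift the paths and the rectangles to $A_K$, and trim a unit square off both sides of each rectangle. The paths missing the trimmed rectangles have width $O(1)$ by the parallel law. A path that meets a trimmed rectangle and leaves the untrimmed one crosses a unit square.

### 3.2. A linear bound

Give $\Sigma_\circ$ the hyperbolic metric with geodesic boundary, that is, the metric of its double. Let $|\alpha|$ be the minimal length of a homotopy class $\alpha$ in this metric. Let $h:\Sigma_\circ\to\Sigma$ be the Teichmüller map in the class of the marking, and let $D$ be its dilatation.

The next proof uses the decay of the area of $\Sigma^k_\circ$, in the spirit of D. Thurston's criterion [Th].

**Proposition 3.1.** *For every tuning, $D\le C(1+W)$. Consequently,*

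$$\sum_\alpha X(\alpha)\,|\alpha|^2\le C(1+W).\tag{3.3}$$

*Proof.* Lift $h$ to $h_k:\Sigma_\circ^k\to\Sigma^k$, compatibly with the marking. Define two conformal metrics on $\Sigma$.

- Let $\rho_1=\|dh_k^{-1}\|$ on $\Sigma^k$, and $\rho_1=0$ elsewhere. Its area is at most $Da_k$, where $a_k$ is the area of $\Sigma_\circ^k$. Since $J(R_\circ)$ has zero area, $a_k\to0$.
- Let $\rho_2$ be the flat metric of height $1$ on the collar of each non-periodic hole of $\Sigma^k$, and $\rho_2=0$ elsewhere. Its area is at most $2^{k+1}W$.

Reflect these objects to the double of $\Sigma$, and let $\gamma$ be a non-contractible closed curve there.

A non-periodic hole together with its collar is a disk. For each passage of $\gamma$ through such a disk that meets the hole, delete the part between the first and the last meeting. The number of these passages is at most $\ell_{\rho_2}(\gamma)$. Map what remains by $h_k^{-1}$, and reconnect the pieces near the corresponding holes of the model by paths of length at most $C_k$. The result is homotopic to $h^{-1}(\gamma)$. Therefore

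$$|\gamma|\le\ell_{\rho_1}(\gamma)+C_k\,\ell_{\rho_2}(\gamma).$$

So the extremal length of $\gamma$ in the double of $\Sigma$ is at least $|\gamma|^2/(4Da_k+C_k'W)$. In the double of $\Sigma_\circ$, a simple closed curve has extremal length at most $C|\gamma|^2$. By Kerckhoff's formula [Ke], $D$ is the supremum of the ratios of these extremal lengths. Hence

$$D\le C(4Da_k+C_k'W).$$

Choosing $k$ with $4Ca_k\le1/2$ gives the first claim.

Finally, the metric $\|dh^{-1}\|$ has area at most $CD$. The vertical segments of $\Pi_\alpha$ have length at least $|\alpha|$ in it, so $\Pi_\alpha$ has area at least $X(\alpha)|\alpha|^2$. This gives (3.3). ∎

## 4. Growth of routes

### 4.1. Routes

A *$k$-route* of an arc $\alpha$ of $\Sigma$ is a sequence of arcs $\widetilde\beta_1,\dots,\widetilde\beta_m$ of $\Sigma^k$ such that

- each $\widetilde\beta_i$ with $i<m$ ends at a non-periodic hole, at which $\widetilde\beta_{i+1}$ starts;
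- their concatenation through these holes represents $\alpha$.

The arcs $\beta_i=R^k(\widetilde\beta_i)$ of $\Sigma$ are the *steps* of the route. By §2.5, routes are the same for all tunings.

If a path $\gamma$ represents $\alpha$, we call the components of $\gamma\cap\Sigma^k$ its *pieces*. Finitely many pieces are essential, and they form a $k$-route of $\alpha$.

**Lemma 4.1.** *For every separated pair there is $k_0$ such that, if $k$ is a multiple of $k_0$, every $k$-route of every arc $\alpha$ satisfies $\sum|\beta_i|\ge2^{k/k_0}|\alpha|$.*

*Proof.* By induction, it suffices to find one $k$ for which $\sum|\beta_i|\ge2|\alpha|$ always holds. We work in the model.

The diameters of the holes tend to zero. So $\overline{\Sigma}_\circ$ has a finite open cover $\mathcal O$ by disks and half-disks such that every non-periodic hole lies in a member of $\mathcal O$.

Represent the steps by geodesics. Cut them into a total of $n\le C\sum|\beta_i|$ segments, each inside one of finitely many disks whose closures avoid the postcritical set. The lifts of these segments under $R_\circ^k$ have diameters tending to zero uniformly as $k\to\infty$.

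Fix $N$. We claim that for large $k$, any $N$ consecutive lifted segments lie, together with the holes between them, in one member of $\mathcal O$. Otherwise, take a Hausdorff limit of counterexamples. It is a connected union of finitely many points and non-periodic holes. Since holes are disjoint, it is a single point or a single hole, which is a contradiction.

As $\alpha$ is essential, it follows that $n>N$. Also,

$$|\alpha|\le C'\lceil n/N\rceil\le\frac{2CC'}N\sum|\beta_i|,$$

where $C'$ depends only on $\mathcal O$. Take $N\ge4CC'$. ∎

### 4.2. Deep pairs

Let $(P_1^0,P_2^0)$ be a separated pair with periods $p_j^0$, and let $k_0$ be its constant from Lemma 4.1. A separated pair $P_j=P_j^0*Q_j$ is called *deep* if each $Q_j$ is a primitive center of period $q_j>1$ and

$$p_j=p_j^0q_j>k_0,\qquad j=1,2.$$

From now on $R_\circ$ is the model of a deep pair. It is itself a tuning of the mating of $P_1^0$ and $P_2^0$. We call the periodic holes of that coarser structure *big holes*. A big hole $L$ of the $j$th cycle is a copy of $K(Q_j)$ and contains $q_j$ periodic holes of $R_\circ$.

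Choose pairwise disjoint closed disk neighborhoods $V_L$ of the big holes. An arc of $\Sigma_\circ$ is *internal* if it has a representative in some $V_L$, and *external* otherwise.

**Lemma 4.2.** *For every finite set $\mathcal A$ of arcs there is $c>0$ such that the following holds.*

1. *If $\alpha$ is external and $k_0\mid k$, then every $k$-route of $\alpha$ with steps in $\mathcal A$ has at least $c\,2^{k/k_0}$ steps.*
2. *If $\alpha$ starts on the $j$th cycle and $p_j^0\mid k$, then every $k$-route of $\alpha$ whose steps are internal arcs of $\mathcal A$ has at least $c\,2^{k/(p_j-p_j^0)}$ steps.*

*Proof.* Fix a representative of each arc of $\mathcal A$, inside some $V_L$ if the arc is internal. Lifting and concatenating these representatives turns a route into a path $\gamma$ representing $\alpha$.

(1) Some component of $\gamma$ outside the big holes is essential in their complement, for otherwise $\alpha$ would be internal. Apply Lemma 4.1 for $(P_1^0,P_2^0)$ to this component. It shows that the essential components of $R_\circ^k(\gamma)$ outside the big holes have total length at least $c\,2^{k/k_0}$, measured in the coarser model. Each step contributes a bounded amount to this total, and the passages through holes contribute nothing.

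(2) Write $Q=Q_j$, $q=q_j$ and $m=k/p_j^0$. Let $z_0=0,z_1,\dots,z_{q-1}$ be the critical cycle of $Q$, with indices modulo $q$. Let $[z_a,z_b]$ denote the segment of the Hubbard tree between two distinct points of the cycle.

If $0$ is not interior to $[z_a,z_b]$, then $Q$ maps this segment homeomorphically onto $[z_{a+1},z_{b+1}]$. Otherwise the segment *splits* into two parts, which are mapped onto $[z_{a+1},z_1]$ and $[z_1,z_{b+1}]$.

Every segment splits within $q$ iterates. Indeed, otherwise $Q^q$ would map it injectively onto itself. Its intersection with $J(Q)$ is infinite by primitivity, contrary to Lemma 2.2.

A segment with endpoint $z_1$ even splits within $q-1$ iterates. Otherwise the $q$th iterate would be applied to a segment with endpoint $0$, which does not split. Hence every $[z_a,z_b]$ is divided into at least

$$N=2^{(m-q)/(q-1)}$$

parts, each mapped by $Q^m$ homeomorphically onto a segment between points of the cycle.

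Let $L$ be the big hole in which $\alpha$ starts. For each segment $[z_a,z_b]\subset L$, choose a point on it that lies in no closed Fatou component. Then choose a cross-cut of $V_L$ that meets $L$ only at this point and separates $z_a$ from $z_b$. We may assume that our representatives meet these cross-cuts finitely many times.

The path $\gamma$ lies in the component $V^k$ of $R_\circ^{-k}(V_L)$ containing $L$. This is a disk in which $L$ is the only preimage of $L$. Say $\gamma$ starts at the hole containing $z_a$. For each $b\ne a$, the parts of $[z_a,z_b]$ give at least $N$ lifted cross-cuts of $V^k$ separating $z_a$ from $z_b$.

For some $b$, the path $\gamma$ meets all of them. Otherwise it would lie in a simply connected domain containing only one periodic hole, and would not be essential. Lifts of the same cross-cut are disjoint, and each step meets the cross-cuts boundedly many times. So the number of steps is at least a constant multiple of $N$. ∎

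## 5. Layers

In this section we establish the *a priori* bounds.

**Theorem 5.1.** *For a deep pair, $W$ and $D$ are bounded over all tunings.*

By Proposition 3.1, it suffices to bound $W$. Suppose that $W_n\to\infty$ along a sequence of tunings $R_n$. Pass to a subsequence for which the limits

$$\xi(\alpha)=\lim X_n(\alpha)/W_n$$

exist. There are finitely many arcs of bounded length, so (3.1) and (3.3) give $\sum\xi(\alpha)=1/2$. The set $\mathcal A=\{\alpha:\xi(\alpha)>0\}$ is therefore non-empty. It is finite, and the rectangles outside $\mathcal A$ have total width $o(W_n)$.

**Lemma 5.2** (Layer Lemma). *Let $\alpha\in\mathcal A$ start at a hole $K$, and let $d$ be the degree of $R_n^k$ on $K$. If every $k$-route of $\alpha$ with steps in $\mathcal A$ has at least $\ell$ steps, then $\xi(\alpha)\le d/\ell$.*

*Proof of Theorem 5.1.* If $K$ belongs to the $j$th cycle, then $d\le2\cdot2^{k/p_j}$. Since $p_j>k_0$, Lemmas 5.2 and 4.2(1), with $k\to\infty$, show that $\mathcal A$ contains no external arcs. Then Lemma 4.2(2) applies to all routes with steps in $\mathcal A$. It gives

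$$\xi(\alpha)\le C\,2^{k/p_j-k/(p_j-p_j^0)}\to0 .$$

So $\mathcal A$ is empty, a contradiction. ∎

### 5.1. Partners

Fix $k$. Let $I$ be a disjoint union of closed intervals, one of length $\xi(\beta)$ for each orientation of each $\beta\in\mathcal A$. Its total length is $1$. For every $n$, linear rescaling lets the points of $I$ label the oriented vertical segments of the rectangles $\Pi_\beta$.

Define $\widetilde I$ in the same way for the lifts of these rectangles to $\Sigma^k$. The projection $\widetilde I\to I$ is an isometry on each interval. We denote reversal of orientation by $x\mapsto\bar x$.

The vertical segments starting at a hole $H$ lift to the disk $\widehat H$ and end on $\partial\widehat H$. Their labels thus have a cyclic order, which we may assume to be independent of $n$.

Call two distinct labels $x,y$ starting at $H$ *partners* if the following holds for all their neighborhoods: the width of the curves in $\widehat H$ joining the two corresponding arcs of $\partial\widehat H$ tends to infinity with $n$. We use this definition both in $I$ and in $\widetilde I$. After a diagonal extraction, any two distinct labels at $H$ that are not partners have neighborhoods for which this width stays bounded.

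Two pairs of partners cannot be linked, since for linked pairs of boundary arcs the product of the two widths is at most $1$. We record three properties.

(a) *Only countably many labels have more than one partner.* Place the labels at $H$ on a circle. If $x$ has two partners, choose three rational points separating $x$ and these partners from each other. If two different labels gave the same ordered triple, we would get two linked pairs.

(b) *Only finitely many labels in $\widetilde I$ have a partner with the same projection.* Such a pair has the form $(x,\tau x)$, where $\tau$ is a deck transformation of the cyclic covering induced by $R^k$ on $\partial\widehat H$. Two such pairs with the same $\tau$ and with $x$ in the same interval are linked.

(c) *Partners in $\widetilde I$ with distinct projections project to partners.* This holds because $R^k$ induces branched coverings of the disks $\widehat H$, of degree at most $2^k$.

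Call $x\in\widetilde I$ *exceptional* if $x$ or $\bar x$ is as in (a) or (b), or projects to a label as in (a). The exceptional set is countable.

### 5.2. The measure of a layer

A *string* is a sequence $x_1,\dots,x_m$ of non-exceptional labels in $\widetilde I$ such that $x_1$ starts at $K$ and each $x_{i+1}$ is the partner of $\bar x_i$. Let the *layer* $E_m$ be the set of last terms of strings of length $m$. It is an analytic set, hence measurable.

By (a)–(c), the projection of $x_m$ determines the projections of $x_{m-1},\dots,x_1$. Given its projection, there are at most $d$ choices for $x_1$, and $x_1$ determines the whole string. So the projection is at most $d$-to-one on $E_m$, and

$$|E_m|\le d\,|I|=d.\tag{5.1}$$

### 5.3. Proof of the Layer Lemma

Fix $\varepsilon>0$. By (5.1), there is an open set $O\supset E_1\cup\dots\cup E_\ell$ with $|O|\le\ell d+\varepsilon$. Choose also an open set $O'$ containing the exceptional labels, with $|O'|\le\varepsilon$.

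Define a metric $\rho$ by multiplying the flat metric of the lifted rectangles by

- $1$ on the vertical segments having a label in $O'$;
- $1/\ell$ on the other vertical segments having a label in $O$.

Set $\rho=0$ elsewhere. For large $n$, its area is at most $(d/\ell+3\varepsilon)W_n$.

Consider the vertical family of $\Pi_\alpha$, which has width $X_n(\alpha)$. Cut its curves into pieces in $\Sigma^k$, and discard three subfamilies.

- Curves with an essential piece that lies in no lift of a rectangle of $\mathcal A$. By (3.2), they have width $o(W_n)$.
- Curves with an essential piece along which the label varies by more than $W_n^{-1/4}$. Such a piece has flat length of order at least $W_n^{3/4}$, while the total flat area is $O(W_n)$. So these curves have width $o(1)$.
- Curves with more than $M$ essential pieces. They have width at most $2^kW_n/M^2$, which is at most $\varepsilon W_n$ for a suitable fixed $M$.

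Each remaining curve gives a sequence $(x_1,\dots,x_m)$ with $m\le M$: the labels of the initial points of its essential pieces. Let $T$ be the compact set of all label sequences of length at most $M$ whose underlying arcs form a $k$-route of $\alpha$. Call a sequence in $T$ *admissible* if each $x_{i+1}$ is either $\bar x_i$ or a partner of $\bar x_i$.

*Non-admissible sequences.* Suppose that this condition fails at some $i$, and let $H$ be the hole where $x_i$ ends. For a curve with nearby labels, take the subcurve from the beginning of the $i$th essential piece to the end of the next one. It lifts to $\widehat H$, where it joins small boundary arcs around $\bar x_i$ and $x_{i+1}$. Hence the curves with nearby labels have bounded width.

*Admissible sequences.* We claim that for large $n$, all curves with nearby labels have $\rho$-length at least $1$. This is clear if the sequence contains an exceptional label.

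Otherwise, repeatedly cancel adjacent terms $x,\bar x$. Cancellation preserves admissibility, because partners are unique. It also preserves the property of being a route of $\alpha$. The outcome is a string, and by hypothesis it has at least $\ell$ terms. Its first $\ell$ terms lie in $O$, so each of the corresponding pieces contributes at least $1/\ell$ to the length. This proves the claim.

Cover $T$ by finitely many such neighborhoods. By subadditivity of width,

$$X_n(\alpha)\le(d/\ell+4\varepsilon)W_n+o(W_n).$$

Since $\varepsilon$ is arbitrary, $\xi(\alpha)\le d/\ell$. ∎

## 6. Passing to the limit

Fix a deep pair and two polynomials $g_1,g_2$ with parameters in $\partial\mathcal M$.

### 6.1. The limiting rational map

**Proposition 6.1.** *There are a quadratic rational map $R$, a domain $\Sigma$ with $\Sigma^1=R^{-1}(\Sigma)\subset\Sigma$, and quasiconformal homeomorphisms $h:\Sigma_\circ\to\Sigma$ and $h_1:\Sigma_\circ^1\to\Sigma^1$ with the following properties.*

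1. *$R\circ h_1=h\circ R_\circ$, and $h_1$ is homotopic to $h|\Sigma_\circ^1$ as a map into $\Sigma$.*
2. *The components of $\widehat{\mathbb C}\setminus\Sigma$ form two cycles of little filled Julia sets, of quadratic-like restrictions of $R^{p_j}$ that are hybrid equivalent to $g_j$.*

*Proof.* Choose centers $g_j^n\to g_j$, and let $R_n$ be the corresponding tunings. By Theorem 5.1, the Teichmüller maps $h^n$ and their lifts $h_1^n$ are uniformly quasiconformal. Normalize $R_n$ so that $h^n$ fixes three given points of $\Sigma_\circ$. Along a subsequence, $h^n$ converges to an embedding $h$. Put $\Sigma=h(\Sigma_\circ)$.

The embeddings $(h^n)^{-1}\circ h_1^n:\Sigma_\circ^1\to\Sigma_\circ$ are uniformly quasiconformal and homotopic to the inclusion. They extend by reflection across the boundaries of the periodic holes. So a subsequence converges to an embedding $e$ with the same properties; the homotopy class rules out a constant limit. Put $h_1=h\circ e$.

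On $h_1(\Sigma_\circ^1)$, the maps $R_n$ converge to the double covering $h\circ R_\circ\circ h_1^{-1}$. Hence they converge to a quadratic rational map $R$, and (1) holds. Since $e$ preserves the periodic boundary circles, each component of $\widehat{\mathbb C}\setminus\Sigma$ is also a component of $\widehat{\mathbb C}\setminus\Sigma^1$. We again call these components, and their iterated preimages, holes.

Let $K$ be the critical hole of the $j$th cycle. Let $A$ and $A'$ be its covering annuli in $\Sigma$ and in $R^{-p_j}(\Sigma)$. The map $R^{p_j}$ induces a double covering $A'\to A$, and the inclusion induces a map $A'\to A$ of degree one.

Extend both maps by reflection across the inner boundary. The first is a local hyperbolic isometry. The second is a strict contraction, since the moduli differ. So $R^{p_j}$ acts on the circle of prime ends of $K$ as an expanding analytic map. A thin neighborhood of this circle gives a quadratic-like restriction with filled Julia set $K$.

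For large $n$, the map $R_n^{p_j}$ has a nearby quadratic-like restriction. Its domain contains the corresponding hole $K^n$, because $h^n\to h$. This hole is full and completely invariant under the restriction, so it is the filled Julia set.

The identification $K^n\cong K(g_j^n)$ preserves the cyclic order of branches, because $\Phi$ is a limit of orientation-preserving homeomorphisms. Thus the Hubbard trees agree, and the straightening is $g_j^n$. In degree two, straightening is continuous in analytic families [DH]. This proves (2). ∎

### 6.2. The semiconjugacy

**Proposition 6.2.** *If $K(g_1)$ and $K(g_2)$ are dendrites, there is a continuous surjection $\pi:J(R_\circ)\to\widehat{\mathbb C}$ with $R\circ\pi=\pi\circ R_\circ$. Two distinct points have the same image if and only if they form a leaf.*

The proof is a version of homotopy shadowing [IS].

*Proof.* The postcritical set of $R$ lies in finitely many disjoint dendrites contained in $J(R)$. By the classification of Fatou components, $J(R)=\widehat{\mathbb C}$.

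Compactify $\Sigma^k=R^{-k}(\Sigma)$ by prime ends, and fix a metric on $\overline\Sigma$. Since the holes are locally connected, the inclusions extend to continuous maps $\iota:\overline\Sigma{}^{k+1}\to\overline\Sigma{}^k$. A *$k$-pullback* of a path in $\overline\Sigma$ is the image under $\iota^k$ of one of its lifts by $R^k$.

*Step 1: shrinking.* We claim that there is $\delta>0$ such that $k$-pullbacks of paths of diameter at most $\delta$ have diameter at most $\varepsilon_k\to0$.

On a disk disjoint from the postcritical set, the inverse branches of the iterates are equicontinuous on compact subsets, and the images of these subsets shrink uniformly (the Shrinking Lemma, see [LM]). Also, a connected subset of $\Sigma$ of small spherical diameter is small in $\overline\Sigma$. This settles the claim for paths away from the boundary.

A path near the boundary shrinks geometrically as long as it is pulled back along the periodic holes, because the circle maps are expanding. Suppose that at step $m$ it moves next to a non-periodic hole. From then on it is pulled back by univalent branches defined on a fixed disk around that hole. If $m\le k/2$, the Shrinking Lemma applies. If $m>k/2$, the $m$th pullback is already small, by uniform continuity of $\iota$, and equicontinuity applies. This proves the claim. The same argument works for the model.

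*Step 2: convergence.* Choose a homotopy from $h\circ\iota$ to $\iota\circ h_1$. Lifting it repeatedly gives homeomorphisms $h_k:\overline\Sigma{}_\circ^k\to\overline\Sigma{}^k$ with $R\circ h_k=h_{k-1}\circ R_\circ$, and homotopies from $h_k\circ\iota$ to $\iota\circ h_{k+1}$. The maps $h_k$ match the holes $\overline U$ of the model with the holes $K_U$ of $R$.

For $z\in J(R_\circ)$, the tracks of these homotopies form a path $\sigma_n(z)$ in $\overline\Sigma$ from $h(z)$ to $\iota^nh_n(z)$. It consists of $\sigma_k(z)$ followed by a $k$-pullback of $\sigma_{n-k}(R_\circ^kz)$.

Let $N_n$ be the least number such that every $\sigma_n(z)$ is a concatenation of $N_n$ paths of diameter at most $\delta$. Fix $k$ with $\varepsilon_k\le\delta/2$. Then

$$N_n\le N_k+\lceil N_{n-k}/2\rceil,$$

so the $N_n$ are bounded. By Step 1, the maps $\iota^nh_n$ converge uniformly on $J(R_\circ)$. Let $\pi$ be their limit, projected to the sphere. It satisfies $R\circ\pi=\pi\circ R_\circ$. The limiting paths $\sigma(z)$ are also concatenations of boundedly many small paths.

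*Step 3: fibers.* Let $U$ be a critical component. On $\partial U$, the limit of the $h_n$ is a degree one map to the circle of prime ends of $K_U$, and it commutes with angle doubling. So it preserves angles. Thus $\pi|\partial U$ is the Carathéodory loop of $K_U\cong K(g_j)$, and it identifies exactly the endpoints of leaves. By pulling back, the same holds on every $\partial U$. The union of the holes is dense in the sphere, so $\pi$ is onto.

It remains to exclude other identifications. Lift $\sigma(R_\circ^kz)$ by $R^k$ to a path starting at $h_k(z)$. It ends at a point $w_k\in\overline\Sigma{}^k$ lying over $\pi(z)$. The image of this path under $h_k^{-1}$ is a lift of $h^{-1}(\sigma(R_\circ^kz))$. So Step 1 for the model gives

$$h_k^{-1}(w_k)\to z .$$

If $\pi(z)$ lies in no hole, then $w_k=\pi(z)$, so $\pi(z)$ determines $z$. If $\pi(z)\in K_U$, then $w_k$ is a prime end of $K_U$ for large $k$, and hence $z\in\partial U$. ∎

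## 7. Conclusions

*Proof of Theorem C.* Apply Proposition 2.4 to the centers of the first renormalizations of $f_{c_1}$ and $f_{c_2}$. It shows that the centers of any two sufficiently deep primitive levels form a separated pair. Fix one such pair $(P_1^0,P_2^0)$, with constant $k_0$. Then choose deeper primitive levels whose periods exceed $k_0$. Their centers $(P_1,P_2)$ form a deep pair. Let $\mathcal M_j$ be the corresponding little copies.

If $c_j'\in\partial\mathcal M_j$, then $f_j=f_{c_j'}$ has the form $P_j*g_j$ with $g_j$ in $\partial\mathcal M$. If $K(f_j)$ is a dendrite, so is $K(g_j)$, since it is homeomorphic to a subcontinuum of $K(f_j)$.

Let $R$ and $\pi$ be given by Propositions 6.1 and 6.2, and let $\varphi_j^\circ$ be the semiconjugacies of the model. The map $\pi\circ\varphi_j^\circ$ collapses leaves, so the formula

$$\varphi_j\circ\pi_{f_j}=\pi\circ\varphi_j^\circ$$

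defines a continuous surjection $\varphi_j:K(f_j)\to\widehat{\mathbb C}$ that semiconjugates $f_j$ to $R$. By Proposition 6.2, the identifications made by $\varphi_1$ and $\varphi_2$ are generated by the ray equivalence of $(P_1,P_2)$ and by leaves. By (2.1), this is exactly the ray equivalence of $(f_1,f_2)$. Since the $K(f_j)$ have no interior, $R$ is a conformal mating. ∎

*Proof of Theorems A and B.* The filled Julia set of an infinitely renormalizable polynomial has no interior, so it is a dendrite when it is locally connected. Also, $\partial\mathcal M\cap\mathcal M_j\subset\partial\mathcal M_j$. Hence Theorem A is the case $c_j'=c_j$ of Theorem C. Theorem B follows from Theorem A and the results of [K, DL] quoted in §1.2. ∎
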